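\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ind}{Ind}

\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\M{{\mathfrak M}}
\def\F{{\mathfrak F}}
\def\m{{\mathfrak m}}
\def\E{{\mathbb E}}
\def\T{{\mathbb T}}
\def\e{{\mathbf e}}
\def\oM{\overline M}
\def\vir{{\mathrm{vir}}}
\def\red{{\mathrm{red}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{The Yau--Zaslow formula in quantum $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a $K3$ surface and $\beta$ an effective class of any divisibility. We lift the Yau--Zaslow formula, and its extension to all genera by Katz, Klemm and Vafa, from virtual cycles to virtual structure sheaves. The resulting holomorphic Euler characteristics, with arbitrary descendent insertions, are obtained from the classical product formula by universal substitutions built from Dedekind sums. Without insertions, all the multiple cover coefficients are integers. The method also shows that the quantum $K$-invariants and the Gopakumar--Vafa invariants of a projective Calabi--Yau threefold determine each other over $\mathbf Z$ in every genus.
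\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a complex projective $K3$ surface and $\beta$ a nonzero effective class. The stack of stable maps $\oM_{g,n}(X,\beta)$ has a reduced obstruction theory of virtual dimension $g+n$. With $\E$ the Hodge bundle, put
\[R_{g,\beta}=\int_{[\oM_g(X,\beta)]^{\red}}c_g(\E^\vee),\qquad n_\beta=R_{0,\beta}.\]
Define $G_d(y)$, for $d\in\mathbf Z$, by
\[\sum_d G_d(y)q^d=\prod_{k>0}\frac1{(1-q^k)^{20}(1-yq^k)^2(1-y^{-1}q^k)^2},\]
and let $G_d=G_d(1)$. The Yau--Zaslow formula \cite{YZ} is
\begin{equation}\label{yz}
n_\beta=\sum_{d|\beta}\frac1{d^3}\,G_{\frac12(\beta/d)^2+1}.
\end{equation}
The primitive case is due to Beauville \cite{B} and Bryan--Leung \cite{BL}. For $\beta=2H$, with $H$ primitive and $H^2=2p-2$, it reads $n_\beta=G_{4p-3}+\frac18G_p$. This is the theorem of Wu \cite{W} and of Lee--Leung \cite{LL}; Gathmann \cite{Ga} had treated $p=2$. Klemm, Maulik, Pandharipande and Scheidegger \cite{KMPS} proved \eqref{yz} for all $\beta$.

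In higher genus, define the Gopakumar--Vafa invariants $b_{h,\beta}$ by
\begin{equation}\label{gv}
F(\lambda,Q):=\sum_{h,\beta}R_{h,\beta}\lambda^{2h-2}Q^\beta
=\sum_{h,\beta}\sum_{l\ge1}\frac{b_{h,\beta}}l\Big(2\sin\frac{l\lambda}2\Big)^{2h-2}Q^{l\beta}.
\end{equation}
Pandharipande and Thomas \cite{PT} proved the Katz--Klemm--Vafa formula
\begin{equation}\label{kkv}
\sum_hb_{h,\beta}\Big(2\sin\frac\lambda2\Big)^{2h}=G_{\frac12\beta^2+1}(e^{i\lambda}).
\end{equation}
Oberdieck and Pandharipande \cite{OP} have recently reduced the multiple cover formula for all cohomological descendents to a GW/PT correspondence in families. On the side of sheaves there is a $K$-theoretic refinement due to Thomas \cite{Th}.

The rational number $R_{g,\beta}$ is one term in a formula for an integer. Let $\cO^{\red}$ be the virtual structure sheaf \cite{Le} of the reduced theory, and let
\[K_{g,\beta}=\chi\big(\oM_g(X,\beta),\,\cO^{\red}\otimes\Lambda_{-1}\E\big).\]
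Riemann--Roch writes $K_{g,\beta}$ as a sum over automorphisms of stable maps, and $R_{g,\beta}$ is the contribution of the identity. Our aim is to calculate the whole sum, in all genera and all classes, and with insertions. Fix a finite sum $t(q)=\sum_\nu t_\nu\alpha_\nu q^{j_\nu}$, where $\alpha_\nu\in K(X)$, $j_\nu\in\mathbf Z$ and the $t_\nu$ are formal variables. Let $L_i$ be the $i$-th cotangent line, put $t(L_i)=\sum t_\nu\, ev_i^*\alpha_\nu\otimes L_i^{j_\nu}$, and set
\[K(\hbar,Q,t)=\sum_{g,n,\beta}\frac{\hbar^{2g-2}Q^\beta}{n!}\,
\chi\Big(\oM_{g,n}(X,\beta),\,\cO^{\red}\otimes\Lambda_{-1}\E\otimes\prod_{i=1}^nt(L_i)\Big).\]

Make $\mathbf C\oplus H^2(X,\mathbf C)$ a ring in which $H^2$ has square zero, and map $K(X)$ to it by $\rk+c_1$. Let $\Lambda$ be the ring of power series in $\hbar$ and the $t_\nu$ over this ring, and let $\m=(\hbar,t_\nu)$. Write $\e(x)=e^{2\pi ix}$. For $a\in(\mathbf Z/m)^*$, let $\bar a$ be its inverse, and let
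\[s(a,m)=\sum_{j\bmod m}((j/m))\,((aj/m))\]
be the Dedekind sum. Here $((x))=x-\lfloor x\rfloor-\frac12$ for $x\notin\mathbf Z$, and $((x))=0$ for $x\in\mathbf Z$. Consider sequences
\[J_r(q)=1-q+\delta_{r,1}\,t(q)+P_r(q),\qquad P_r\equiv0\pmod{\hbar^{r-1}\m},\qquad r\ge1.\]
Each $P_r$ is to be a power series in $\hbar$ and the $t_\nu$ whose coefficients are rational functions of $q$, vanishing at $\infty$, with poles only at roots of unity. For $M\ge1$ and $k\in\mathbf Z/M$ put
\[W_{M,k}(\psi)=\sum_{rm=M}\frac{\hbar^{M-r}}r\,e^{-\frac{r\psi}{12m}}
\sum_{a\in(\mathbf Z/m)^*}\e\Big(\frac{k\bar a}m-s(a,m)\Big)\,J_r\Big(\e\big(\tfrac am\big)e^{\frac{r\psi}m}\Big),\]
with every coefficient expanded as a Laurent series at $\psi=0$.

\begin{thm}\label{main}
There is exactly one sequence $(J_r)$ such that, for all $M$ and $k$,
\begin{equation}\label{rh}
W_{M,k}(\psi)=-\psi\,e^{-\tau_{M,k}/\psi}\big(A_{M,k}+O(\psi)\big)
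\end{equation}
for some $\tau_{M,k}\in\m$ and $A_{M,k}\in1+\m$. Let $\lambda_{M,k}$ be the scalar part of $M\hbar^M/A_{M,k}$. Then
\begin{multline*}
K(\hbar,Q,t)+\sum_{c\ge2}\frac1cK(\hbar^c,Q^c,0)\\
=\sum_\beta\sum_{M,l\ge1}\ \sum_{k\in\mathbf Z/M}
\frac{G_{\frac12\beta^2+1}(e^{il\lambda_{M,k}})}{l\,\big(2\sin(l\lambda_{M,k}/2)\big)^2}\;e^{l\beta\cdot\tau_{M,k}}\,Q^{lM\beta}.
\end{multline*}
\end{thm}

Here $\beta$ is paired with the $H^2$ part of $\tau_{M,k}$. The left side determines $K$ by M\"obius inversion. Condition \eqref{rh} is solved order by order by the recursion \eqref{polar} below, and for $t=0$ it does not involve $X$. The theorem contains \eqref{yz}, because the polynomial part of the quasi-polynomial $j\mapsto\chi(\oM_{0,1}(X,\beta),\cO^{\red}\otimes L_1^j)$ has slope $-2n_\beta$.

Next we show that the denominators cancel. We do this for all characteristic numbers at once. Let $\T=T^{\red}-\E^\vee$, let $P$ be an integer polynomial in the exterior powers of $\T$, $\T^\vee$ and $\E$, and define $K_{g,\beta}(P)$ by inserting $P$ into $K_{g,\beta}$.

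\begin{thm}\label{int}
There are integers $c_{g,h,d}(P)$, independent of $X$ and $\beta$, such that
\[K_{g,\beta}(P)=\sum_{d\beta'=\beta}\ \sum_{h=0}^gc_{g,h,d}(P)\,b_{h,\beta'}.\]
The number $c_{g,0,d}(P)$ is the corresponding invariant of the total space of $\cO_{\mathbf P^1}(-1)^{\oplus2}$ in genus $g$ and degree $d$. For $P=1$, with $t=0$ in $\lambda_{M,k}$,
\begin{equation}\label{coef}
\sum_gc_{g,h,d}(1)\,\hbar^{2g-2}=\sum_{clM=d}\frac{\mu(c)}{cl}\sum_{k\in\mathbf Z/M}\Big(2\sin\frac{l\lambda_{M,k}(\hbar^c)}2\Big)^{2h-2}.
\end{equation}
\end{thm}

Thus $\oM_0(X,\beta)$ has the same $K$-theoretic characteristic numbers as a disjoint union, over $d|\beta$, of $G_{\frac12(\beta/d)^2+1}$ copies of the space of $d$-fold covers of a rigid $\mathbf P^1$. For $\beta=2H$, this is the shape of the geometric decomposition used in \cite{Ga,W}. The simplest case is
\begin{equation}\label{zero}
K_{0,\beta}=\sum_{d|\beta}d^2\,G_{\frac12(\beta/d)^2+1},\qquad K_{0,2H}=G_{4p-3}+4G_p.
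\end{equation}

The proofs apply equally to threefolds.

\begin{thm}\label{cy}
Let $Y$ be a smooth projective Calabi--Yau threefold. Define $F$ and $b_{h,\beta}$ by \eqref{gv} from its Gromov--Witten invariants, and define $K$ using $\cO^{\vir}$ and $\T=T^{\vir}$. Then
\begin{equation}\label{master}
K(\hbar,Q,t)+\sum_{c\ge2}\frac1cK(\hbar^c,Q^c,0)=\sum_{M\ge1}\sum_{k\in\mathbf Z/M}F\big(\lambda_{M,k},\,Q^Me^{\tau_{M,k}}\big),
\end{equation}
and Theorem \ref{int} holds with the same integers. The transformation from $(b_{h,\beta})_{h\le g}$ to $(K_{h,\beta})_{h\le g}$ is invertible over $\mathbf Z$.
\end{thm}

In particular the $b_{h,\beta}$ are integers. This gives a new proof, for projective threefolds, of the theorem of Ionel and Parker \cite{IP}.

The argument has two steps. In the first, we send a stable map with an automorphism to its quotient. The virtual class of the space of quotients is a zero-cycle, so each term of the Riemann--Roch formula is an integral over finitely many fibres. The integral over a fibre does not change when the quotient curve is smoothed abstractly, away from $X$. This leaves a universal integral $\Phi$ attached to one smooth curve (sections 1 and 2). In the second step we calculate $\Phi$. We write it as a sum over trees in section 3 and sum the trees in section 4. Integrality is proved in section 5, by applying the first step to local curves.

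The genus zero relation between quantum $K$-invariants and Gopakumar--Vafa invariants of threefolds was predicted by Jockers--Mayr \cite{JM} and Garoufalidis--Scheidegger \cite{GS}. It was proved by Chou and Lee \cite{CL2}, who also proposed the general comparison \cite{CL1}. The coefficient $d^2$ in \eqref{zero} is taken from their theorem. The description of generating functions by their expansions at roots of unity is due to Givental--Tonita \cite{GT}, and Givental \cite{Gi2} gave a graph sum for general targets in all genera. Sections 3 and 4 follow their strategy, though we derive what we need directly. The test geometries of section 5 are the elementary clusters of \cite{IP}; reduction to local curves is also the theme of \cite{Pa}.

Formula \eqref{kkv} is an input to this paper, and we do not reprove it. In positive genus we do not treat invariants of $X$ without the factor $\Lambda_{-1}\E$.

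\section{Decomposition of the inertia stack}

On an inertia stack, each $K$-theory class $W$ splits into eigenspaces $W_\xi$ of the tautological automorphism $\gamma$. Put $\ch_\gamma W=\sum\xi\ch W_\xi$. Let $\cT$ be the multiplicative class defined as follows. If $\ell$ is a line bundle with $c_1(\ell)=x$, and $\gamma$ acts on $\ell^\vee$ by $\xi$, then $\cT(\ell)$ is $x/(1-e^{-x})$ for $\xi=1$ and $1/(1-\xi e^{-x})$ otherwise. If instead only $\gamma^r$ acts, by $\xi$ on $\ell^\vee$, the induced bundle of rank $r$ satisfies
\begin{equation}\label{ind}
\cT(\Ind_r\ell)=\frac x{1-e^{-rx}}\quad(\xi=1),\qquad
\cT(\Ind_r\ell)=\frac1{1-\xi e^{-rx}}\quad(\xi\ne1).
\end{equation}
In particular $\cT(\Ind_r\cO)=1/r$.

\begin{thm}[\cite{Ka,To,RS}]\label{krr}
Let $N$ be a closed substack of a smooth projective Deligne--Mumford stack, with a perfect obstruction theory. The fixed part of this theory defines a virtual class on the inertia stack $IN$, and the Riemann--Roch class of $\cO^{\vir}$ is $\cT(T^{\vir})\cap[IN]^{\vir}$. In particular
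\[\chi(N,\cO^{\vir}\otimes W)=\int_{[IN]^{\vir}}\cT(T^{\vir})\ch_\gamma W.\]
\end{thm}

Stacks of stable maps admit such embeddings; see \cite{Kr}. The integral is still an integer when $W$ is only a topological orbifold $K$-theory class. Indeed, $W$ extends to a neighbourhood of $N$, and $\cO^{\vir}$ gives a class supported on $N$. Their product is a class on the ambient compact orbifold, and the integral is its index by \cite{Ka}.

We treat two cases together. Each has a target $Y$, a rank $3$ bundle $V$ on $Y$ with $c_1(V)=0$, a class $\cS$ on $\oM_{g,n}(Y,\beta)$, and zero-cycles $Z_{h,\beta}$ of degree $R_{h,\beta}$ on $\oM_h(Y,\beta)$.

1) $Y=X$, $V=T_X\oplus\cO$, $\cS=\cO^{\red}\otimes\Lambda_{-1}\E$, and $Z_{h,\beta}=c_h(\E^\vee)\cap[\oM_h(X,\beta)]^{\red}$.

2) $Y$ is a Calabi--Yau threefold, $V=T_Y$, $\cS=\cO^{\vir}$, and $Z_{h,\beta}=[\oM_h(Y,\beta)]^{\vir}$.

In both cases $\T=R\pi_*f^*V+T_\M$, where $\pi$ is the universal curve and $T_\M$ is the tangent complex of the stack $\M_{g,n}$ of prestable curves.

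\begin{defn}
A morphism $u:D'\to D$ of prestable curves is a contraction if $Ru_*\cO_{D'}=\cO_D$. Let $\F$ be the stack of triples $(D,C\to D,\gamma)$, where $D$ is a connected prestable curve of genus $h$, $C\to D$ is a stable map from a connected $n$-pointed curve of genus $g$, and $\gamma$ is an automorphism of this map such that $C/\gamma\to D$ is a contraction. Let $\rho:\F\to\M_h$ be the map remembering $D$.
\end{defn}

Note that $\F$ is empty unless $h\le g$.

\begin{lem}\label{dec}
The stack $\F$ is smooth, and $\rho$ is proper on each connected component. The inertia stack of $\oM_{g,n}(Y,\beta)$ is the open and closed part of
\[\bigsqcup_{h,\beta'}\F\times_{\M_h}\oM_h(Y,\beta')\]
on which $C$ has class $\beta$. Integrating over this part,
\begin{equation}\label{sum}
\chi(\cS\otimes W)=\sum_{h,\beta'}\int_{\rho^!Z_{h,\beta'}}\cT(\T)\ch_\gamma W.
\end{equation}
\end{lem}

\begin{proof}
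The quotient of a family of prestable curves by a finite cyclic group is a family of prestable curves, and its formation commutes with base change.

Being a contraction is an open condition. It is also closed. To see this, take $u:D'\to D$ over a discrete valuation ring, with generic fibre a contraction. Then $\cO_D\to u_*\cO_{D'}$ is an isomorphism outside finitely many closed points. Since $D$ is Cohen--Macaulay and $D'$ is flat over the base, it is an isomorphism. So the fibres of $u$ are connected, and equality of genera gives $R^1u_*\cO_{D'}=0$. Thus $\F$ is open and closed in the relative inertia of the stack of stable maps to the universal curve over $\M_h$. This proves properness.

A contraction extends uniquely to each deformation of its source. Hence $\F$ is \'etale over the stack of pointed prestable curves with an automorphism of finite order, which is smooth.

Let $f:C\to Y$ be a stable map with an automorphism $\gamma$, and let $D\to Y$ be the stabilization of the unpointed map $C/\gamma\to Y$. Then $C\to D$ is stable. Conversely, given a point of the fibre product, the composite $C\to D\to Y$ is stable. These constructions are mutually inverse.

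The fixed part of $R\Gamma(C,f^*T_Y)$ is $R\Gamma(D,T_Y|_D)$, and the fixed part of $\E$ is the Hodge bundle of $D$. So the fixed part of the obstruction theory, reduced or not, has the same $K$-theory class as the theory obtained by base change along $\rho$. A virtual class depends only on the stack and this $K$-theory class \cite{Si}. The virtual class of the inertia stack is therefore $\rho^!$ of that of $\oM_h(Y,\beta')$. Now \eqref{sum} follows from Theorem \ref{krr} and, in case 1), from
\[\ch_\gamma\Lambda_{-1}\E=c_h\big((\E^\vee)^{\gamma}\big)\,\cT(-\E^\vee).\qedhere\]
\end{proof}

Let $\Sigma$ be a general smooth curve of genus $h$. The fibre $\rho^{-1}(\Sigma)$ is smooth of the expected dimension. Let $\F^\circ_{g,n,M}$ be its part where $C\to\Sigma$ has degree $M$. Put $\T_0=3R\pi_*\cO+T_\M$ and
\[\Phi^\circ_{h,M,\beta}=\sum_{g,n}\frac{\hbar^{2g-2}}{n!}\int_{\F^\circ_{g,n,M}}\cT(\T_0)\prod_{i=1}^n\ch_\gamma t(L_i).\]
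In this integral, $\ch\alpha_\nu$ stands for $\rk\alpha_\nu+(\beta\cdot c_1(\alpha_\nu))[pt]\in H^*(\Sigma)$. The next proposition is the subject of section 2.

\begin{prop}\label{red}
We have $K(\hbar,Q,t)=\sum_{h,M,\beta}R_{h,\beta}\,\Phi^\circ_{h,M,\beta}\,Q^{M\beta}$. Moreover, there are numbers $a_{g,h,M}(P)$, independent of $Y$ and $\beta$, with
\[K_{g,\beta}(P)=\sum_{M\beta'=\beta}\sum_{h\le g}a_{g,h,M}(P)\,R_{h,\beta'}.\]
\end{prop}

Define $\F_{g,n,M}$ and $\Phi_{h,M,\beta}$ in the same way, but allow $C$ to be disconnected, with $g=1-\chi(\cO_C)$. The quotient $C/\gamma$ is still connected.

If $C$ has $c>1$ connected components, then $\gamma$ permutes them cyclically, and $n=0$. Choosing one component $C_1$ gives a covering of degree $c$, which is the stack of pairs $(C_1,\gamma^c)$. By \eqref{ind}, induction multiplies the degree $j$ part of $\cT(\T_0)$ by $c^{\,j-\rk\T_0^\gamma}$. Since $\rk\T_0^\gamma$ is the dimension of the stack, the integral is unchanged. Hence
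\begin{equation}\label{disc}
\Phi_{h,M,\beta}=\Phi^\circ_{h,M,\beta}+\sum_{c|M,\ c>1}\frac1c\,\Phi^\circ_{h,M/c,\beta}\big|_{\hbar\to\hbar^c,\ t=0}.
\end{equation}
Sections 3 and 4 prove the following.

\begin{prop}\label{phi}
Condition \eqref{rh} has a unique solution, and
\[\Phi_{h,M,\beta}=\sum_{k\in\mathbf Z/M}\lambda_{M,k}^{2h-2}\,e^{\beta\cdot\tau_{M,k}}.\]
\end{prop}

The two propositions and \eqref{disc} give \eqref{master} in both cases. For $Y=X$, substituting \eqref{gv} and \eqref{kkv} gives Theorem \ref{main}.

\section{Proof of Proposition \ref{red}}

By \eqref{sum}, it suffices to evaluate the integral over $\rho^![f]$ for a single point $[f:D\to Y]$ of $\oM_h(Y,\beta')$. This is an integral over the fib $\rho^{-1}(D)$, against the refined pull-back of the point $[D]\in\M_h$.

On this fibre, the integrand depends on $f$ only through $f^*V$ and the classes $f^*\ch\alpha_\nu\in H^*(D)$. The bundle $f^*V$ has degree zero on every component of $D$. It therefore deforms to $\cO_D^{\oplus3}$, and we may replace $\T$ by $\T_0$. The class $f^*\ch\alpha_\nu$ equals $\rk\alpha_\nu+c_1(\ell_\nu)$, where $\ell_\nu=\det f^*\alpha_\nu$.

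Let $B$ be the base of a small connected versal deformation of the abstract curve $D$. The line bundles $\ell_\nu$ extend over $B$, since $H^2(D,\cO_D)=0$. So the integrand extends to $\F\times_{\M_h}B$. Each connected component of this stack is smooth, and is proper over $B$. By conservation of number, we may calculate its contribution over a general point of $B$, that is, over a general smooth curve $\Sigma$.

A component that does not dominate $B$ contributes zero. On a dominating component, $C\to D$ has the same degree $M$ over every irreducible component of $D$, so $C$ has class $M\beta'$. On $\Sigma$, the degree of $\ell_\nu$ is $\beta'\cdot c_1(\alpha_\nu)$. Thus the point $[f]$ contributes $\sum_M\Phi^\circ_{h,M,\beta'}Q^{M\beta'}$, which is independent of $f$. Summing over $Z_{h,\beta'}$ proves the first formula.

The second is proved in the same way, with
\[a_{g,h,M}(P)=\int_{\F^\circ_{g,0,M}}\cT(\T_0)\ch_\gamma P(\T_0,\E).\]

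\section{Calculation of $\Phi_{h,M,\beta}$, Part I}

Let $(C\to\Sigma,\gamma)$ be a point of $\F_{g,n,M}$. The curve $C/\gamma$ is $\Sigma$ with trees of rational curves attached.

A point of the normalization of $C$ has \emph{type} $(r,\zeta)$ if its orbit has length $r$ and $\gamma^r$ acts on its cotangent line by $\zeta$. We always write $\zeta=\e(a/m)$ in lowest terms. Nearby orbits have length $rm$, and the point is \emph{ramified} if $m>1$. If $\psi$ is the cotangent class at the image of the point in the quotient, we put
\[z=r\psi/m,\qquad q=\zeta e^z.\]

Consider a node whose orbit has length $r$. It is \emph{balanced} if $\gamma^r$ acts trivially on its smoothing parameter, and \emph{folded} if $\gamma^r$ exchanges its branches. Balanced nodes can be smoothed equivariantly. Unbalanced nodes persist over a whole connected component of the stack.

Let $\omega_{\log}$ be the dualizing sheaf twisted by the markings. The logarithmic tangent sequence of $\M_{g,n}$ gives
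\begin{equation}\label{tan}
\T_0=3R\pi_*\cO-R\pi_*\omega_{\log}^{-1}+\sum_{\text{nodes}}\big(\cO(\Delta)-\cO\big),
\end{equation}
where $\Delta$ runs over the local branches of the boundary. By \eqref{ind}, an orbit of $r$ nodes contributes to $\cT$ of the last sum the factor
\begin{equation}\label{node}
\frac{r\Delta}{1-e^{-r\Delta}}\quad\text{if balanced},\qquad
\frac r{1-qq'}\quad\text{if unbalanced and not folded}.
\end{equation}
Here $q$ and $q'$ belong to the two branches. For an unbalanced folded orbit, the branches form a single orbit of length $2r$, and the factor is $r/(1-q)$.

Let $\F'$ be the variant of $\F_{g,n,M}$ in which there are no folded nodes, and every unmarked orbit of smooth ramified points carries an \emph{auxiliary} marking. These markings are unordered and count towards stability. Let $\T_0'$ be the class \eqref{tan} formed with all the markings.

\begin{lem}\label{aux}
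In the definition of $\Phi_{h,M,\beta}$, we may replace $\F_{g,n,M}$ by $\F'$ and $\cT(\T_0)$ by $\cT(\T_0')\prod(1-q)$, where the product is over the auxiliary orbits.
\end{lem}

\begin{proof}
Forget the auxiliary markings and stabilize. A nontrivial automorphism of $\mathbf P^1$ of finite order has exactly two fixed points. So the only components that become unstable are \emph{bridges}: contracted copies of $\mathbf P^1$ with an involution that exchanges two nodes and fixes two auxiliary points. A bridge is collapsed to a folded node, and conversely a bridge can be inserted at any folded node.

Each orbit of bridges has one extra automorphism of order two, which fixes the nodes and exchanges the auxiliary points. So over a component of $\F_{g,n,M}$ with $b$ orbits of unbalanced folded nodes, the proper map from $\F'$ has degree $2^{-b}$.

Collapsing bridges does not change $R\pi_*\cO$ or the $L_i$, and the dualizing sheaf pulls back to the dualizing sheaf. Hence an auxiliary orbit with cotangent line $L$ adds $\Ind_rL^{-1}$ to $-R\pi_*\omega_{\log}^{-1}$. This multiplies $\cT$ by $1/(1-q)$.

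Finally, an orbit of $r$ folded nodes is replaced by an orbit of $2r$ nodes, with $q'=1$ on the bridge. If the nodes are balanced, then $\Delta$ pulls back to $2\Delta'$, and \eqref{node} is unchanged. If they are unbalanced, the factor doubles, which compensates for the degree $2^{-b}$.
\end{proof}

Cut the curves of $\F'$ at their unbalanced nodes. The quotient falls into connected pieces, which are the vertices of a tree. The piece containing $\Sigma$ is the root. Over each piece lies a possibly disconnected admissible $\mathbf Z/M_v$-cover, in the sense of \cite{ACV}. Its marked orbits and cut orbits are the \emph{flags} of the vertex. They have types $(r,\zeta)$ with $rm=M_v$. An edge joins two flags with the same $r$, and these can be glued in $r$ ways.

Fix a vertex with $n$ flags and quotient of genus $h_v$, and write $M$ for $M_v$. Its stack of covers maps to $\oM_{0,n}$ or, for the root, to the Fulton--MacPherson space $\Sigma[n]$. The local monodromies are $r_i\bar a_i$, up to a common sign. The degree of this map is $M^{2h_v-1}$ if they sum to zero in $\mathbf Z/M$, and is zero otherwise. So the degree equals
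\begin{equation}\label{deg}
M^{2h_v-2}\sum_{k\in\mathbf Z/M}\prod_i\e(k\bar a_i/m_i).
\end{equation}
Let $\kappa_j$ be the push-forward of $c_1(\omega_{\log})^{j+1}$ from the quotient curve. Let $\delta=\sum r\Delta$, summed over the orbits of nodes of the cover.

\begin{lem}\label{vertex}
On the stack of covers at a vertex,
\[\cT\big(3R\pi_*\cO-R\pi_*\omega_{\log}^{-1}\big)
=e^{\delta/12}\exp\Big(\sum_{j\ge1}\sigma_j\kappa_j\Big)\prod_i\frac{\e(-s(a_i,m_i))}{r_i}\,e^{-z_i/12},\]
where $\exp(\sum\sigma_j\psi^j)=M\psi\,e^{M\psi/12}/(e^{M\psi}-1)$.
\end{lem}

\begin{proof}
Write the class as $2U+U'$, with $U=R\pi_*\cO$ and $U'=R\pi_*(\cO-\omega_{\log}^{-1})$.

The bundle $\omega_{\log}$ is pulled back from the quotient, and is trivial at markings and nodes. By Grothendieck--Riemann--Roch \cite{Ch2}, each of the $M$ eigenspaces of $U'$ has Chern character $\sum_j(-1)^j\kappa_j/j!$, where $\kappa_0=2h_v-2+n$. By \eqref{ind},
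\begin{equation}\label{kappa}
\cT(U')=M^{2-2h_v-n}\exp\Big(\sum_{j\ge1}\sigma_j\kappa_j-\frac{M\kappa_1}{12}\Big).
\end{equation}

Next, $U^\vee=-R\pi_*\omega$. Comparing $\cT$ on a line bundle and on its dual gives
\[\cT(U)^2=\cT(U+U^\vee)\cdot{\det}'(-\gamma\,|\,R\pi_*\omega)\cdot e^{c_1(\E)},\]
where the prime omits the invariant part. We evaluate the three factors in turn.

By Mumford's relation for covers \cite{BGP}, the eigenspaces of $U+U^\vee$ have no higher Chern characters. For a smooth cover, $U+U^\vee$ is the alternating sum of its Betti cohomology. As a representation this is $(2-2h_v-n)\Ind_M\cO+\sum_i\Ind_{r_i}\cO$. Hence
\[\cT(U+U^\vee)=M^{2h_v-2+n}\prod_ir_i^{-1}.\]

By the Chevalley--Weil formula, the eigenvalue $\e(j/M)$ has multiplicity
\[h_v-1+\sum_i(1-l_i/m_i)\]
in $R\pi_*\omega$, where $1\le l_i\le m_i$ and $l_i\equiv\bar a_ij\bmod m_i$. For $0<j<M$ we have $-\e(j/M)=\e\big(((j/M))\big)$. Also $1-l_i/m_i$ equals $\frac12-((\bar a_ij/m_i))$, unless $m_i|j$, in which case it is $0$. The sum of $((j/M))$ vanishes both over all $j$ and over the multiples of $m_i$. So the determinant is the value of $\e$ at
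\[-\sum_i\sum_{j\bmod M}((j/M))\,((\bar a_ij/m_i))=-\sum_is(\bar a_i,m_i)=-\sum_is(a_i,m_i).\]
The first equality is the distribution relation for $((x))$.

Finally, Mumford's formula on the cover gives $12c_1(\E)=M\kappa_1-\sum z_i+\delta$. Multiplying the three factors by \eqref{kappa} proves the lemma.
\end{proof}

For a flag of type $(r,\zeta)$ with $rm=M$, put
\[w_k(r,\zeta)=r^{-1}\hbar^{M-r}\,\e\big(k\bar a/m-s(a,m)\big).\]

\begin{prop}\label{rules}
The series $\Phi_{h,M,\beta}$ is a sum over rooted trees, each weighted by the inverse order of its automorphism group. Each vertex has a label $(M_v,k_v)$ with $k_v\in\mathbf Z/M_v$, and $M_v=M$ at the root. Each flag has a type as above. The contribution of a tree is the integral, over $\Sigma[n]\times\prod\oM_{0,n_v}$, of the product of the following factors.

{\rm 1)} A vertex gives $(M_v\hbar^{M_v})^{2h_v-2}$.

{\rm 2)} A leg gives $w_{k_v}(r,\zeta)\,e^{-z/12}\big(1-q+\delta_{r,1}t(q)\big)+\delta_{\zeta,1}\psi$.

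{\rm 3)} An edge, with flags $(r,\zeta)$ at $v$ and $(r,\zeta')$ at $v'$, gives
\[r^4\hbar^{2r}\,w_{k_v}(r,\zeta)\,w_{k_{v'}}(r,\zeta')
\Big(\frac{e^{-(z+z')/12}}{1-qq'}+\frac{\delta_{\zeta\zeta',1}}{z+z'}\Big).\]
This is a power series in $z$ and $z'$.

Classes of $H^*(\Sigma)$ at a vertex other than the root are pulled back from the point of $\Sigma$ over which that vertex lies.
\end{prop}

\begin{proof}
By Riemann--Hurwitz,
\[2g-2=\sum_vM_v(2h_v-2)+\sum_{\text{flags}}(M_v-r)+\sum_{\text{edges}}2r.\]
Together with \eqref{deg} and Lemma \ref{vertex}, this gives 1), and a factor $w_{k_v}e^{-z/12}$ for every flag. Ordinary markings have $r=1$ and give $t(q)$. By Lemma \ref{aux}, auxiliary markings give $1-q$; they have $\zeta\ne1$.

An unbalanced edge gives $r$ from gluing and $r/(1-qq')$ from \eqref{node}. Normalizing its nodes changes $U$ by $\Ind_r\cO$ and does not change $U'$, which gives a further $r^2$. This is 3) for $\zeta\zeta'\ne1$.

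The balanced nodes at a vertex give $\prod\varphi(r\Delta)$, where $\varphi(y)=ye^{y/12}/(1-e^{-y})$. Write $\varphi=1+(\varphi-1)$ and expand the product as a sum over boundary strata. This creates new edges, each carrying $(\varphi(r\Delta)-1)/\Delta$, where now $r\Delta=-z-z'$. Gluing contributes $r$. In order to give the two new flags their factors from Lemma \ref{vertex}, we must divide by the product of those factors. Since $s(-a,m)=-s(a,m)$, that product is $r^{-2}e^{-(z+z')/12}$. The result is 3) for $\zeta\zeta'=1$.

The $\kappa$ classes are additive over the vertices of a stratum. By the standard push-forward formula \cite{MZ}, inserting $\exp(\sum\sigma_j\kappa_j)$ is the same as adding any number of unordered legs, each carrying
\[\psi\big(1-e^{-\sum\sigma_j\psi^j}\big)=\psi+M_v^{-1}e^{-M_v\psi/12}(1-e^{M_v\psi}).\]
That formula uses only the fact that the forgetful map is the universal curve, so it also applies to $\Sigma[n]$. These legs supply the remaining terms of 2), those of type $(M_v,1)$. They are $O(\psi^2)$, so a rational vertex that is stable only because of them contributes zero, for reasons of dimension.
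\end{proof}

\section{Calculation of $\Phi_{h,M,\beta}$, Part II}

We first sum over the flags at a single vertex. Write $[\ ]_+$ and $[\ ]_-$ for the nonnegative and negative parts of a Laurent series. For $u=\sum u_j\psi^j\in\Lambda[[\psi]]$ with $u_0,u_1\in\m$, put
\[N(u)=-\sum_{n\ge2}\frac1{n!}\int_{\oM_{0,n+1}}\frac{u(\psi_1)\cdots u(\psi_n)}{\psi+\psi_0}.\]
For reasons of dimension, this converges $\m$-adically, and each term contains at least two factors $u_0$.

\begin{lem}\label{cone}
Let $\tau\in\m$ be the solution of $\tau=\sum u_j\tau^j/j!$, and let $A=1-\sum u_{j+1}\tau^j/j!$.

{\rm 1)} Suppose $[W]_+=u-\psi$. Then $W=-\psi e^{-\tau'/\psi}(A'+O(\psi))$ for some $\tau'\in\m$ and some $A'$ if and only if $[W]_-=N(u)$. In that case $\tau'=\tau$ and $A'=A$.

{\rm 2)} If $A^0$ is the scalar part of $A$, then
\[\sum_{n\ge0}\frac1{n!}\int_{\Sigma[n]}u(\psi_1)\cdots u(\psi_n)=(A^0)^{2-2h}e^{\beta\cdot\tau}.\]
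\end{lem}

\begin{proof}
For $c\in\m$, define $u^c$ by $u^c-\psi=[e^{c/\psi}(u-\psi)]_+$. Then $u^c_0=0$ exactly when $c=\tau$, and $u_1^\tau=1-A$. The integrated string equation \cite{Gi1} says
\[e^{c/\psi}\big(u-\psi+N(u)\big)=u^c-\psi+N(u^c).\]
Since $N(u^\tau)=0$, the series $u-\psi+N(u)$ has the stated form. Conversely, suppose $W$ has that form. Then $e^{\tau'/\psi}W$ equals its nonnegative part $u^{\tau'}-\psi$, and has no constant term. So $\tau'=\tau$, and $W$ is determined by $u$. This proves 1).

By the string and divisor equations, replacing $u$ by $u^c$ multiplies the sum in 2) by $e^{-\beta\cdot c}$. Take $c=\tau$. Since $\dim\Sigma[n]=n$, only the scalar part of $u_1^\tau$ then contributes. The dilaton equation gives
\[\int_{\Sigma[n]}\psi_1\cdots\psi_n=(2h-2)(2h-1)\cdots(2h-3+n),\]
and the binomial theorem finishes the proof.
\end{proof}

A \emph{branch} is the part of a tree that lies beyond an edge. It has a distinguished flag $(r,\zeta')$. Let $P_r(q)$ be the sum of the contributions of all branches with the given $r$, where the distinguished flag carries
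\[r^4\hbar^{2r}\,w_{k'}(r,\zeta')\,\frac{e^{-z'/12}}{1-q\zeta'e^{z'}}.\]
Here $q$ is a free variable and $z'$ is nilpotent.

We check that $P_r$ has the form required in the introduction. After summing over the labels $k_v$, a branch describes a curve $C'$ with $r$ distinguished points and $n$ ordinary markings. Its power of $\hbar$ is $2r-2\chi(\cO_{C'})$. As in Lemma \ref{aux}, forgetting the auxiliary points leaves $C'$ stable apart from bridges. If $n=0$, the exponent is therefore at least $r$. If $n>0$, then $C'$ is connected, and the exponent is at least $2r-2$. So $P_r\equiv0$ modulo $\hbar^{r-1}\m$. For given $r$, $n$ and $\chi(\cO_{C'})$, only finitely many strata occur. Each gives a rational function of $q$ that vanishes at $\infty$ and has poles only at roots of unity.

Form $J_r$ and $W_{M,k}$ from these $P_r$. At a vertex labelled $(M,k)$, let $u_{M,k}(\psi)$ be the sum of all legs and all branches that can be attached at one flag. The edge factor in Proposition \ref{rules} is regular in $z$. Its second summand has only negative powers of $z$ when $z'$ is nilpotent. So the edge factor equals the nonnegative part of its first summand, and
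\begin{equation}\label{plus}
u_{M,k}-\psi=[W_{M,k}]_+.
\end{equation}

For the same reason, the negative part of the first summand is minus the second summand. The latter occurs only for $\zeta'=\zeta^{-1}$. In that case the first vertex of the branch also has $M_v=rm=M$, and
\[z+z'=\frac rm(\psi+\psi_0),\qquad w_k(r,\zeta)\,w_k(r,\zeta^{-1})=r^{-2}\hbar^{2M-2r}.\]
Sum over everything attached to that vertex. The constants multiply to
\[r^4\hbar^{2r}\cdot(M\hbar^M)^{-2}\cdot r^{-2}\hbar^{2M-2r}\cdot\frac mr=\frac1M,\]
and we obtain
\begin{equation}\label{polar}
\big[e^{-z/12}J_r(\zeta e^z)\big]_-=\frac1M\sum_{k\in\mathbf Z/M}\frac{N(u_{M,k})}{w_k(r,\zeta)},\qquad M=rm,\quad z=\frac{r\psi}m.
\end{equation}

The map $(r,\zeta)\mapsto r\bar a$ is a bijection from the types with $rm=M$ onto $\mathbf Z/M$. By Fourier inversion, \eqref{polar} is equivalent to $[W_{M,k}]_-=N(u_{M,k})$ for all $k$. By Lemma \ref{cone}, this is condition \eqref{rh}. Applying the second part of that lemma at the root, we find
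\[\Phi_{h,M,\beta}=\sum_k(M\hbar^M)^{2h-2}(A^0_{M,k})^{2-2h}e^{\beta\cdot\tau_{M,k}},\]
which is the formula of Proposition \ref{phi}.

It remains to prove uniqueness. By Lemma \ref{cone}, any solution of \eqref{rh} satisfies \eqref{polar}, with $u_{M,k}$ defined by \eqref{plus}. Suppose that two solutions agree modulo $\hbar^{r-1}\m^j$ for every $r$; this holds for $j=1$. Then their series $u_{M,k}$ agree modulo $\hbar^{M-1}\m^j$. Each term of $N$ has two factors $u_0\in\m$, so the series $N(u_{M,k})$ agree modulo $\hbar^{M-1}\m^{j+1}$. By \eqref{polar}, the polar parts of the $P_r$ agree modulo $\hbar^{r-1}\m^{j+1}$, and these determine the $P_r$. Induction on $j$ completes the proof of Proposition \ref{phi}.

\section{Proof of Theorems \ref{int} and \ref{cy}}

Substitute \eqref{gv} into the second formula of Proposition \ref{red}. This gives the expansion of Theorem \ref{int}, with universal complex numbers $c_{g,h,d}(P)$. For $P=1$, Proposition \ref{phi} and M\"obius inversion of \eqref{disc} give \eqref{coef}.

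To show that these numbers are integers, we add a third case to the two of section 1. Let $Y$ be a smooth curve of genus $h_0$ with a theta characteristic $\theta$, and let $V=T_Y\oplus\theta\oplus\theta$. On $\oM_g(Y,d)$, with $d>0$, the class $\Theta=-R\pi_*f^*\theta$ has rank $\nu=g-1-d(h_0-1)$. This is half the virtual dimension. Put
\[Z_{g,d}=(-1)^\nu c_{2\nu}(\Theta+\Theta^\vee)\cap[\oM_g(Y,d)]^{\vir}.\]
The following construction adapts those of Polishchuk--Vaintrob \cite{PV}, Chiodo \cite{Ch1} and Lee--Parker \cite{LP}.

\begin{lem}
There is a topological $K$-theory class $\varepsilon$ on $\oM_g(Y,d)$ such that \eqref{sum} holds for $\cS=\cO^{\vir}\otimes\varepsilon^2$.
\end{lem}

\begin{proof}
Represent $R\pi_*f^*\theta$ by a map of bundles $\partial:B_0\to B_1$. The differential $f^*\theta^2\to\omega_C$ and the trace give a morphism $\mathrm{Sym}^2R\pi_*f^*\theta\to\cO[-1]$. Locally it is a chain map, that is, a pairing $\phi:B_0\otimes B_1\to\cO$ with $\phi(x,\partial x)=0$. A partition of unity gives a global continuous pairing with this property, inducing the same pairing of $H^0$ with $H^1$.

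A nonzero section $x$ of $f^*\theta$ is nonzero on some component that is not contracted. So $x\,df\ne0$, and $\phi(x,\cdot)\ne0$ by Serre duality. Use a Hermitian metric to regard $\phi(x,\cdot)$ as a vector $\phi^\sharp x\in B_1$. For every $x\in B_0$ this vector is orthogonal to $\partial x$. Hence the real linear map $\partial+\phi^\sharp:B_0\to B_1$ is injective. Let $E$ be its cokernel, an oriented real orbibundle.

The pull-back of the Thom class of $B_1$ along this map is a multiple of the Thom class of $B_0$. Let $\varepsilon$ be the multiplier. On the inertia stack,
\[\ch_\gamma\varepsilon=e(E^\gamma)\,\cT(B_0-B_1).\]
If $E^\gamma$ has real rank $2\nu'$, then
\[e(E^\gamma)^2=(-1)^{\nu'}c_{2\nu'}(E^\gamma\otimes\mathbf C),\qquad E^\gamma\otimes\mathbf C=\Theta^\gamma+(\Theta^\gamma)^\vee.\]
Since $\Theta^\gamma$ is the class $\Theta$ of the quotient map $D\to Y$, the proof of Lemma \ref{dec} applies.
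\end{proof}

Section 2 used only \eqref{sum}, $\rk V=3$ and $c_1(V)=0$. So the expansion of Theorem \ref{int} holds in the third case, with the same coefficients. Its left side is an integer, by the remark after Theorem \ref{krr}.

The degrees of the $Z_{g,d}$ are the equivariant Gromov--Witten invariants of the total space of $\theta\oplus\theta$ for the antidiagonal action. By Bryan--Pandharipande \cite[\S7]{BP},
\[\exp F(\lambda,Q)=\sum_\eta Q^{|\eta|}\prod_{\square\in\eta}\Big(2\sin\frac{\mathrm{hook}(\square)\,\lambda}2\Big)^{2h_0-2},\]
where $\eta$ runs over all partitions. Put $x=(2\sin\frac\lambda2)^2$. For $h_0\ge1$, the coefficients of this series lie in $\mathbf Z[x]$, the ring of symmetric integer Laurent polynomials in $e^{i\lambda}$. So do the coefficients of its plethystic logarithm, which is $\sum b_{h,d}x^{h-1}Q^d$. Thus all $b_{h,d}$ are integers, and $b_{h,1}=\delta_{h,h_0}$.

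For $h_0=0$ we may take $B_0=0$. Then $\cS$ is the virtual structure sheaf for $\cO(-1)^{\oplus2}$, whose only nonzero Gopakumar--Vafa invariant is $b_{0,1}=1$ \cite{FP}. This identifies $c_{g,0,d}(P)$.

For every $h_0\le g$ we now know that
\[c_{g,h_0,d}(P)+\sum_{d'|d,\ d'<d}\ \sum_{h\le g}c_{g,h,d'}(P)\,b_{h,d/d'}\in\mathbf Z.\]
Induction on $d$ proves Theorem \ref{int}, in both cases of section 1.

Since $\lambda_{1,0}=\hbar+O(\hbar^2)$, formula \eqref{coef} gives $c_{g,g,1}(1)=1$. So $K_{g,\beta}-b_{g,\beta}$ is an integer combination of the $b_{h,\beta}$ with $h<g$ and the $b_{h,\beta'}$ with $h\le g$ and $\beta'$ of smaller degree. The transformation is therefore unitriangular, and Theorem \ref{cy} follows.

For a Calabi--Yau threefold, the genus zero theorem of Chou and Lee \cite{CL2} gives $K_{0,\beta}=\sum_{d|\beta}d^2\,b_{0,\beta/d}$. Applied to the quintic, where $b_{0,1}\ne0$, this shows that $c_{0,0,d}(1)=d^2$. Formula \eqref{zero} follows.

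We end by checking the class $\beta=2H$ of \cite{W} directly from the recursion. Take $t=0$, $M=2$ and $\epsilon=(-1)^k\hbar$. We have $P_1=O(\hbar^2)$. The only branch of order $\hbar^2$ with $r=2$ is a bridge, and it gives $P_2=8\hbar^2/(1-q)+O(\hbar^4)$. So \eqref{plus} reads
\[u_{2,k}=\psi+\tfrac12\big(e^{-\psi/6}-e^{11\psi/6}\big)+\epsilon\big(e^{-\psi/24}+e^{11\psi/24}\big)
+4\epsilon^2\Big[\frac{e^{-\psi/6}}{1-e^{2\psi}}\Big]_++O(\epsilon^3).\]
Lemma \ref{cone} gives
\[\tau_{2,k}=2\epsilon+\tfrac32\epsilon^2+O(\epsilon^3),\qquad A_{2,k}=1+\tfrac54\epsilon+\tfrac{99}{32}\epsilon^2+O(\epsilon^3).\]
Therefore $\lambda_{2,0}^{-2}+\lambda_{2,1}^{-2}=\frac12\hbar^{-4}+\frac{31}8\hbar^{-2}+O(1)$. The coefficient of $\hbar^{-2}Q^{2H}$ in \eqref{master} is
\[K_{0,2H}=n_{2H}+\tfrac{31}8\,n_H=\big(G_{4p-3}+\tfrac18G_p\big)+\tfrac{31}8G_p=G_{4p-3}+4G_p.\]

\end{document}
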